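\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Crit}{\mathbf{Crit}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\begin{document}

\title[Universality up to the upper critical dimension]{Scaling limits and universality: Critical long-range percolation up to and including the upper critical dimension}
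\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a universality theorem for the metric scaling limit of critical percolation on transitive weighted graphs. It requires no branching process approximation, no triangle condition and no small parameter.

We apply it to percolation with weights of order $\|x-y\|^{-s}$ on a $d$-dimensional torus or hierarchical ball with $n$ vertices. For every $s<4d/3$ there is a critical window in which the maximal components have the \ER{} limit in the Gromov--Hausdorff--Prokhorov topology. This was known for $s<5d/6$. At the upper critical dimension $s=4d/3$ (with $d\le5$ for the torus), the model with periodic boundary conditions at the infinite-volume critical point still has the \ER{} limit, but its components have size $n^{2/3}(\log n)^{1/6}$. For the hierarchical lattice these results prove a conjecture of Hutchcroft. On the cycle and on all hierarchical lattices we also show that the \ER{} limit fails at the critical point when $4d/3<s<2d$.
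\end{abstract}

\maketitle

\section{Introduction}

Aldous \cite{Ald} found the limit law of the component sizes of the \ER{} random graph with edge probability $n^{-1}+\lambda n^{-4/3}$. Addario-Berry, Broutin and Goldschmidt \cite{ABG} (see also \cite{ABGM}) then showed that the components themselves, with distances divided by $n^{1/3}$ and masses by $n^{2/3}$, converge to a sequence $\Crit(\lambda)$ of compact metric measure spaces. A central problem in the area is to determine which critical models share this limit.

Power-law weights $\|x-y\|^{-s}$ in dimension $d$ are a natural family in which to look for the boundary of the class, because they interpolate between the complete graph and the nearest-neighbor lattice. Baslingker, Bhamidi, Broutin, Sen and Wang \cite{BBBSW} proved a universality principle for graphs assembled from barely subcritical components, or blobs. They applied it to $L^3$ graphons, including $|x-y|^{-s}$ on the interval for $s<1/6$. Chatterjee, Maniyar and Sen \cite{CMS} used that principle to reach $s<5d/6$ on the torus and the hierarchical lattice. The boundary is expected to be the upper critical dimension $s=4d/3$. In particular, Hutchcroft \cite[Section 7.1]{Hier} conjectured that critical hierarchical percolation with periodic boundary conditions is in the \ER{} class for $d<s\le4d/3$, endpoint included. See \cite{LPS} for related predictions on finite-size scaling.

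There are two obstacles. First, when $s>d$ the random graph has a positive density of short cycles, so the comparison with a branching process used in \cite{BBBSW} is unavailable. For models with nontrivial local geometry, the closest results are the metric limit for the hypercube \cite{BBN} and the limit of the component sizes on high-dimensional tori \cite{BN} (where a metric version is announced). Both rely on a small triangle diagram. Second, at $s=4d/3$ the triangle diagram diverges, and the scale $n^{2/3}$ is itself wrong.

\subsection{Main contributions of this paper}
Theorem~\ref{thm:univ} derives the metric scaling limit from conditions on four moments of the cluster size along an increasing family of kernels. It assumes nothing about distances or diameters. We then prove the following.
\begin{enumerate}
\item[(i)] Every sequence of transitive weighted graphs whose small weights carry enough total mass is in the \ER{} class (Theorem~\ref{thm:trans}). The hypothesis concerns only the list of weights at a vertex, not their arrangement. It covers all $s<4d/3$ in every dimension.
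\item[(ii)] For $d<s\le4d/3$ (and $s<d+2$ on the torus), the periodic model at the infinite-volume critical point converges to $\Crit(0)$ (Theorem~\ref{thm:lr}). As far as we know, the case $s=4d/3$ is the first \ER{} limit proved at an upper critical dimension.
\item[(iii)] On the cycle and on hierarchical lattices, the range in (ii) cannot be extended past $4d/3$ (Theorem~\ref{thm:converse}).
\end{enumerate}

We build on several earlier ideas. From \cite{BBBSW} we take the blob theorem and the device of subtracting a constant from the kernel. Differential equations for susceptibilities and mean distances appear in \cite{BBSW}. Adding edges in order of length, comparing the cluster moments with their mean-field equations, and bootstrapping with the tree-graph inequality is Hutchcroft's method \cite{Hier,H1}. Our proofs of (ii) and (iii) also use his infinite-volume theorems \cite{Hier,H1,H2,H3}; Theorems~\ref{thm:univ} and~\ref{thm:trans} do not.

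The main new work concerns distances. At $s=4d/3$ there are only about $\log n$ large blobs, so the usual estimates, which lose a factor $\log n$, are too weak. We bound high moments of the distance in terms of its unknown mean. We then bound all diameters by a chaining argument whose loss depends only on the number of large blobs. This last step is similar in spirit to the analysis of the minimum spanning tree in \cite{ABR}.

\medskip
\noindent\textit{\textbf{Organization of the paper:}}
The models are defined in Section~\ref{sec:models}, and Section~\ref{sec:prelim} collects preliminaries. The universality theorem is stated in Section~\ref{sec:res} and its applications in Section~\ref{sec:app}. Sections~\ref{sec:pf1} and~\ref{sec:pf2} contain the respective proofs. Section~\ref{sec:disc} lists what remains open.

\subsection{Models}\label{sec:models}

\subsubsection{Transitive weighted graphs}
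Let a group act transitively on a set $V$ of size $n$, and fix $o\in V$. A \emph{kernel} is a symmetric invariant function $\kappa:V^2\to[0,\infty)$. Its \emph{mass} is $|\kappa|=\sum_y\kappa(o,y)$. In the multigraph $G(\kappa)$, distinct vertices $x,y$ are joined by a Poisson$(\kappa(x,y))$ number of edges, independently over pairs. Thus they are adjacent with probability $1-e^{-\kappa(x,y)}$. The diagonal of $\kappa$ does not affect the graph.

\subsubsection{Long-range percolation with periodic boundary conditions}
Let $\LL$ be either $\Z^d$ with a norm, or the hierarchical lattice $\HH=\bigoplus_{i\ge1}(\Z/b\Z)^d$, where $b\ge2$ and $\|x\|=b^{\max\{i:x_i\ne0\}}$ for $x\neq0$. For $0<\alpha<d$ put $J(x)=\|x\|^{-d-\alpha}$ and $J(0)=0$. Let $\beta_c\in(0,\infty)$ be the critical point of percolation on $\LL$ with edge probabilities $1-e^{-\beta J(x-y)}$.

Let $V_L$ be the following quotient of $\LL$, with $n=L^d$ elements. For $\Z^d$ it is $(\Z/L\Z)^d$. For $\HH$ we take $L=b^k$ and keep the first $k$ coordinates. For $f:\LL\to[0,\infty)$ and $x\in V_L$, let $f^L(x)$ be the sum of $f$ over all lifts of $x$. We identify $f^L$ with the kernel $f^L(x-y)$. The periodic model is $G(\beta J^L)$.

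\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and mode of convergence}
Dependence on $n$ is usually suppressed. We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$. For random quantities, $f\sim g$ means $f/g\to1$ in probability. We abbreviate ``with probability tending to one'' to whp.

Let $\cC_i(G)$ be the $i$-th largest component of $G$. We say that $G_n$ \emph{converges to $\Crit(\lambda)$ with scales $(A_n,M_n)$} if the sequence $(\cC_i(G_n))_{i\ge1}$, with graph distance divided by $A_n$ and counting measure divided by $M_n$, converges in law to $\Crit(\lambda)$ in the product Gromov--Hausdorff--Prokhorov (GHP) topology. See \cite[Section 2]{BBBSW} for the definitions. The masses of the limit spaces are Aldous's excursion lengths $\gamma_1(\lambda)>\gamma_2(\lambda)>\dots>0$.

\subsection{The blob theorem}
Let $B_i$ be finitely many finite connected graphs, with weights $x_i>0$, and let $q>0$. Spread the mass $x_i$ uniformly on $B_i$. Independently for each pair $i\neq j$, with probability $1-e^{-qx_ix_j}$, join $B_i$ and $B_j$ by one edge with uniform endpoints. Put $\sigma_k=\sum_ix_i^k$ and $\tau=\sum_ix_i^2u_i$, where $u_i$ is the mean distance between two independent uniform vertices of $B_i$. Let $\Delta$ be the largest diameter of a blob.

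\begin{thm}[{\cite{Ald}, \cite[Theorems 2.2 and 3.4]{BBBSW}}]\label{thm:blob}
Suppose $\sigma_3/\sigma_2^3\to1$, $q-1/\sigma_2\to\lambda$, $x_{\max}/\sigma_2\to0$, and, for some $\eta_0,r_0>0$,
\[
\frac{x_{\max}}{\sigma_2^{3/2+\eta_0}}\to0,\qquad
\frac{\sigma_2^{r_0}}{x_{\min}}\to0,\qquad
\frac{\Delta\sigma_2^{3/2-\eta_0}}{\tau+\sigma_2}\to0,\qquad
\frac{\sigma_2x_{\max}\Delta}{\tau}\to0 .
\]
Then the components, ranked by mass and with distances multiplied by $\sigma_2^2/(\sigma_2+\tau)$, converge in law to $\Crit(\lambda)$. Their masses converge in law in $\ell^2$. For each $i$, the surplus of the $i$-th component, with its blobs contracted to points, is tight.
\end{thm}

\subsection{Correlation inequalities}
Let $\cC(x)$ be the cluster of $x$ in $G(\kappa)$. Put $h(x,y)=1+\dist(x,y)$ if $x\lr y$, and $h(x,y)=0$ otherwise. For $k\ge1$ define
\[
m_k=\E|\cC(o)|^k,\quad D_k=\sum_y\E h(o,y)^k,\quad
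\chi=m_1,\quad \zeta=\frac{m_2}{\chi},\quad \ell=\frac{D_1}{\chi},\quad \phi=\frac{m_2}{\chi^3},
\]
and set $D_0=\chi$. We use the size-biased expectation $\hE F=\chi^{-1}\E\sum_{y\in\cC(o)}F(y)$. Under it, $|\cC|=|\cC(o)|$ has mean $\zeta$ and $h=h(o,y)$ has mean $\ell$.

\begin{lem}\label{lem:basic}
The following hold for every kernel.
\begin{enumerate}
\item[(a)] $m_k\le\binom k2\chi^2m_{k-1}$ for $k\ge2$, and $D_k\le k!\,\chi^{k+1}$.
\item[(b)] $\chi\le\zeta\le\chi\ell\le\chi^2$.
\item[(c)] For $S\subseteq V$, let $h^S$ be the function $h$ of the graph with $S$ deleted, taken to be zero if an argument is in $S$. Then $\sum_{y,z}\pr(h^S(y,z)\ne h(y,z))\le|S|D_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first bound is a variant of the tree-graph inequality \cite{AN}. Given $x_1,\dots,x_k\in\cC(o)$, take a spanning tree rooted at $o$ and a pair $i<j$ whose last common ancestor $w$ is deepest. Three events then occur disjointly: $w\lr x_i$, $w\lr x_j$, and the connection of $o$ to $w$ and the other $k-2$ points. Apply the BK inequality and sum. For the second bound, $h(o,y)^k$ counts $k$-tuples of vertices on a geodesic. After ordering, such a tuple gives $k+1$ disjoint connections.

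(b) Only $\zeta\le\chi\ell$ needs proof. Order the self-avoiding paths from $o$ to $y$ by length, and condition on $\gamma$ being the first open one. This conditions the pairs outside $\gamma$ on a decreasing event. Moreover, $|\cC(o)|$ is at most the sum, over the $h(o,y)$ vertices of $\gamma$, of their cluster sizes without the edges of $\gamma$. By Harris's inequality the conditional mean of $|\cC(o)|$ is at most $h(o,y)\chi$. Summing over $y$ gives $m_2\le\chi D_1$.

(c) For each connected pair $(y,z)$ pick a geodesic uniformly. If $h^S(y,z)\neq h(y,z)$, this geodesic meets $S$. By transitivity, the expected number of chosen geodesics through any given vertex is $D_1$.
\end{proof}

\section{Results: Universality}\label{sec:res}

A \emph{flow} to a kernel $\kappa$ is a decomposition
\[
\kappa_t=\kappa_0+\int_0^tP_s\,ds\quad(0\le t\le T),\qquad \kappa=\kappa_T+\frac{\eps}{n}.
\]
Here $\eps>0$, $\kappa_0$ is any kernel, and $P_t$ is a piecewise constant family of kernels of mass one. Let $v_t$ be a number with $\max P_t\le1/v_t$, and let $\rho_t=\eps+T-t=|\kappa-\kappa_t|$ be the mass still to be added. A subscript or argument $t$ refers to $G(\kappa_t)$. Define
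\begin{equation}\label{eq:eN}
e_t=\frac1{v_t}\Big(m_2(t)+\frac{m_4(t)}{\chi_tm_2(t)}\Big),\qquad
N=\frac{n\chi_T}{\zeta_T^2}=\frac{n}{\phi_T^2\chi_T^3}.
\end{equation}
The quantity $e_t$ measures the interaction between the clusters at the two ends of a new edge. One should think of $N$ as the number of large clusters at time $T$.

\begin{ass}\label{cond:flow}
For each $n$ we have a flow to a kernel $\kappa$, and as $n\to\infty$:
\begin{enumerate}
\item[(a)] $\eps\to0$ and $\liminf\rho_0>0$;
\item[(b)] for every sequence $t=t_n$ with $\rho_t\to0$, we have $\rho_t\chi_t\to1$, $e_t\to0$ and $\chi_t^3/v_t=O(1)$;
\item[(c)] $N\to\infty$ and $N^{1/3}(\eps\chi_T-1)\to\lambda\in\R$.
\end{enumerate}
\end{ass}

\begin{thm}\label{thm:univ}
Under Condition~\ref{cond:flow}, $G(\kappa)$ converges to $\Crit(\lambda)$ with scales
\begin{equation}\label{eq:scales}
A=\ell_TN^{1/3}=n^{1/3}\,\frac{\ell_T}{\chi_T}\,\phi_T^{-2/3},\qquad
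M=\zeta_TN^{2/3}=n^{2/3}\phi_T^{-1/3}.
\end{equation}
\end{thm}

\begin{rem}
No rates are required: $N$ may diverge arbitrarily slowly, and $\phi_T$ may tend to zero. Lemma~\ref{lem:basic}(a) gives
\begin{equation}\label{eq:crude}
e_t\le19\chi_t^3/v_t .
\end{equation}
This bound suffices above the upper critical dimension, but not at it.
\end{rem}

\section{Results for the associated random graph models}\label{sec:app}

\subsection{Transitive weighted graphs}
Let $W=W_n$ be kernels of mass one that vanish on the diagonal, with $W_{\min}=\min_{x\ne y}W(x,y)>0$. Put $\Phi(z)=\sum_y(W(o,y)\wedge z)$.

\begin{ass}\label{cond:spread}
For every sequence $z=z_n\to0$ with $z\ge W_{\min}$, we have $\Phi(z)/z^{1/4}\to\infty$.
\end{ass}

\begin{thm}\label{thm:trans}
Under Condition~\ref{cond:spread}, for every $\lambda\in\R$ there are sequences $\beta_n,A_n,M_n$ such that $G(\beta_nW)$ converges to $\Crit(\lambda)$ with scales $(A_n,M_n)$. If $\Phi(z)\gtrsim z^\theta$ on $[W_{\min},1]$ for some $\theta<1/4$, then $A_n\asymp n^{1/3}$ and $M_n\asymp n^{2/3}$.
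\end{thm}

\begin{cor}\label{cor:power}
Let $0\le s<4d/3$. Consider symmetric translation-invariant weights on $V_L$ that are comparable to $\|x-y\|^{-s}$ in the quotient distance, and normalize them to have mass one. Then Theorem~\ref{thm:trans} applies, with $A_n\asymp n^{1/3}$ and $M_n\asymp n^{2/3}$.
\end{cor}

\subsection{Long-range percolation at the critical point}

\begin{thm}\label{thm:lr}
Let $0<\alpha\le d/3$, and assume $\alpha<2$ if $\LL=\Z^d$. There are $c>0$ and a sequence $A_n$ such that, with
\[
M_n=\begin{cases}c\,n^{2/3},&\alpha<d/3,\\ c\,n^{2/3}(\log n)^{1/6},&\alpha=d/3,\end{cases}
\]
the graph $G(\beta_cJ^L)$ converges to $\Crit(0)$ with scales $(A_n,M_n)$. More generally, for every $\lambda\in\R$, the graph $G(\beta_cJ^L+\lambda M_n^{-2})$ converges to $\Crit(\lambda)$ with the same scales.

If $\alpha<d/3$, then $A_n\sim c'n^{1/3}$ for some $c'>0$. If $\alpha=d/3$, then
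\[
n^{1/3}(\log n)^{-1/6}\lesssim A_n\lesssim n^{1/3}(\log n)^{1/3}.
\]
\end{thm}

The restriction $\alpha<2$ is automatic for $d\le5$. That $\beta_c$ corresponds to $\lambda=0$ parallels the result of \cite{BN} for finite-range models in high dimensions.

\begin{thm}\label{thm:converse}
Let $d/3<\alpha<d$, and assume $\alpha<1$ if $\LL=\Z^d$. There are no $\lambda\in\R$ and $M_n>0$ for which $(|\cC_i(G(\beta_cJ^L))|/M_n)_{i\ge1}$ converges in law to $(\gamma_i(\lambda))_{i\ge1}$ in the product topology, even along a subsequence.
\end{thm}

Thus for $\LL=\Z$ and for every hierarchical lattice, with $0<\alpha<d$, the critical periodic model is in the \ER{} class if and only if $\alpha\le d/3$.

\section{Proofs: Universality}\label{sec:pf1}

Throughout this section we assume Condition~\ref{cond:flow}. Estimates are asserted for large $n$ and for all $t$ with $\rho_t\le u$. Here $u>0$ is a small constant, which we decrease finitely many times. In Sections~\ref{sec:mom} and~\ref{sec:chain}, $o(1)$ denotes a quantity that is uniformly small when $n$ is large and $\rho_t$ is small. In this sense, Condition~\ref{cond:flow}(b) says that $\rho_t\chi_t=1+o(1)$, $e_t=o(1)$ and $\chi_t^3\lesssim v_t$.

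We couple the graphs $G_t=G(\kappa_t)$ and $G=G(\kappa)$ increasingly, so that edges between $x$ and $y$ arrive at rate $P_t(x,y)$. Primes denote $t$-derivatives, which exist at all but finitely many times.

\subsection{Moments along the flow}\label{sec:mom}

\begin{lem}\label{lem:ode}
For any flow,
\begin{gather}
m_k'\le\frac12\sum_{j=1}^k\binom{k+1}jm_jm_{k+1-j},\label{eq:mk}\\
\chi^2-\frac{m_3}{v}\le\chi'\le\chi^2,\qquad
3\chi m_2-\frac{3m_4}{v}\le m_2'\le3\chi m_2.\label{eq:m12}
\end{gather}
\end{lem}

\begin{proof}
The quantity $nm_k$ is the expected sum of $|C|^{k+1}$ over all clusters $C$. Hence
\[
m_k'=\frac12\sum_{j=1}^k\binom{k+1}j\sum_yP(o,y)\,\E\big[|\cC(o)|^j|\cC(y)|^{k+1-j};\,y\notin\cC(o)\big].
\]
Conditioning on $\cC(o)$ shows that the expectation is at most $m_jm_{k+1-j}$. By Harris's inequality it is at least $m_jm_{k+1-j}-\E[|\cC(o)|^{k+1};y\in\cC(o)]$. The $P$-average of the subtracted term is at most $m_{k+2}/v$.
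\end{proof}

Moments are log-convex, so $m_3/\chi^2\le m_4/(\chi m_2)$. Thus \eqref{eq:m12} gives
\begin{equation}\label{eq:rates}
(\log\chi)'=(1+O(e_t))\chi,\qquad(\log\zeta)'=(2+O(e_t))\chi.
\end{equation}

\begin{lem}\label{lem:size}
We have $m_k\lesssim\chi\zeta^{k-1}$ for $k\le9$, and $m_3\le4\chi\zeta^2$.
\end{lem}

\begin{proof}
Put $f_k=m_k/(\chi\zeta^{k-1})$, so that $f_1=f_2=1$. If $f_j$ is bounded for $j<k$, then \eqref{eq:mk} and \eqref{eq:rates} yield
\[
f_k'\le\chi\big(C_k-(k-2+o(1))f_k\big),\qquad\text{with }C_3=3.
\]
At the time when $\rho=u$ we have $\chi\le2/u$, so $f_k$ is bounded there by Lemma~\ref{lem:basic}(a). The differential inequality keeps it bounded afterwards. Finally, $\int\chi\,dt$ grows like $\log(u/\rho)$. So $f_3\le4$ once $\rho$ is small enough, and we decrease $u$ accordingly.
\end{proof}

Lemmas~\ref{lem:basic}(a) and~\ref{lem:size}, with the Cauchy--Schwarz inequality, give
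\begin{equation}\label{eq:mixed}
\hE\big[|\cC|^ih^j\big]\lesssim\zeta^i\chi^j\qquad(i\le4,\ j\le8).
\end{equation}
This measures distances on the scale $\chi$, which may be much larger than $\ell$. The next lemma obtains the correct scale.

\begin{lem}\label{lem:dist}
We have $(\log\ell)'=(1+O(e_t))\chi$ and $D_8\lesssim\chi\ell^8$.
\end{lem}

\begin{proof}
For a function $F$ of $h_1=h(o,w)$ and $h_2=h(y,z)$, put
\[
Q[F]=\sum_yP(o,y)\,\E\Big[\ind\{y\notin\cC(o)\}\sum_{w\in\cC(o)}\sum_{z\in\cC(y)}F\Big].
\]
Summing over $o$ shows that $Q$ is symmetric in $h_1$ and $h_2$. A new edge either merges two clusters or falls inside one. Therefore $D_k'=Q[(h_1+h_2)^k]-S_k$, where $S_k\ge0$ is the rate of loss through shortcuts. Conditioning on $\cC(o)$ gives
\begin{equation}\label{eq:Q}
Q[h_1^k]=Q[h_2^k]\le\chi D_k .
\end{equation}

\emph{First moment.} Condition on $\cC(o)$ and apply Lemma~\ref{lem:basic}(c) with $S=\cC(o)$. By \eqref{eq:mixed},
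\[
Q[h_1]\ge\chi D_1-\frac{D_1}{v}\,\chi\hE[|\cC|h]\ge\chi D_1(1-Cm_2/v).
\]
Edges fall inside a cluster $C$ at rate at most $|C|^2/v$. Using $\zeta\le\chi\ell$, we get
\[
S_1\le\frac{\chi}{v}\hE[|\cC|^2h]\lesssim\frac{\chi^2\zeta^2}{v}\le\chi D_1\frac{m_2}{v}.
\]
Hence $(\log D_1)'=(2+O(e_t))\chi$, which gives the first claim.

\emph{Eighth moment.} Put $f=D_8/(\chi\ell^8)$ and fix a large $K$. Given $\cC(o)$, Markov's inequality and Lemma~\ref{lem:basic}(c) bound the $P$-average of the expected number of $z$ with $y\notin\cC(o)$ and $h(y,z)>K\ell$ by $\chi(1/K+\xi)$, where $\xi=\ell|\cC(o)|/v$. We have $\xi\le1/K+K^3\xi^4$. Also, by \eqref{eq:mixed} and $\zeta\le\chi\ell$,
\[
\hE[h^8\xi^4]\lesssim\chi^8(\ell\zeta/v)^4\le\ell^8(\chi^3/v)^4\lesssim\ell^8 .
\]
Thus $Q[h_1^8\ind\{h_2>K\ell\}]\le\chi^2\ell^8(2f/K+C_K)$. Split according to whether $h_2\le K\ell$, and use \eqref{eq:Q} and H\"older's inequality. This gives
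\[
Q[h_1^7h_2]\le\chi^2\ell^8\big(Kf^{7/8}+(2f/K+C_K)^{7/8}f^{1/8}\big).
\]
Now $(h_1+h_2)^8\le h_1^8+h_2^8+C(h_1^7h_2+h_1h_2^7)$. Choosing $K$ large, we obtain $D_8'\le\chi^2\ell^8(3f+C)$. Since $(\log(\chi\ell^8))'=(9+o(1))\chi$, it follows that $f'\le\chi(C-5f)$. As $f$ is bounded when $\rho=u$, it stays bounded.
\end{proof}

For later use, we note that \eqref{eq:rates} and Lemma~\ref{lem:dist} imply
\begin{equation}\label{eq:slow}
|(\log\phi)'|+|(\log(\ell/\chi))'|\lesssim e_t/\rho_t .
\end{equation}

\subsection{Diameter bounds by chaining}\label{sec:chain}
Call a cluster of $G_t$ \emph{$t$-light} if its size is less than $\zeta_t/4$, and \emph{$t$-heavy} otherwise. Let $H$ be either $G_T$ or $G$. Let $H_t$ consist of $G_t$ together with all edges of $H$ whose two endpoints lie in $t$-light clusters. The graph $H_t$ is uniformly subcritical in the following sense.

\begin{lem}\label{lem:light}
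For $k\in\{0,8\}$, with the convention $0^0=1$,
\[
\E\sum_{x,y}\dist_H(x,y)^k\,\ind\{x\lr y\text{ in }H_t\}\lesssim n\chi_t\ell_t^k .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:size} and the Paley--Zygmund inequality, the event $|\cC|\ge\zeta_t/2$ has size-biased probability at least $1/16$ at time $t$. Hence
\begin{equation}\label{eq:contract}
\rho_t\,\E\big[|\cC(o)|\wedge(\zeta_t/4)\big]\le\tfrac{31}{32}\rho_t\chi_t\le0.98 .
\end{equation}
Suppose $x\lr y$ in $H_t$. Then there are distinct clusters $C_0,\dots,C_j$ of $G_t$, all light if $j\ge1$, and vertices $x_i,y_i\in C_i$, such that $x_0=x$, $y_j=y$, and each $y_{i-1}x_i$ is an edge added after time $t$. With $h$ computed in $G_t$,
\[
\dist_H(x,y)^k\le(j+1)^k\sum_{i=0}^jh(x_i,y_i)^k .
\]
The added edges are independent of $G_t$, and their kernel has mass at most $\rho_t$.

Fix $i$ and $j$, and sum $h(x_i,y_i)^k$ over all such chains. Reveal $C_i$ first; it contributes $nD_k(t)$. Reveal the other clusters one at a time, moving away from $C_i$. Each is a cluster of the graph with the earlier ones deleted. We have $|C|\ind\{C\text{ light}\}\le|C|\wedge(\zeta_t/4)$, and the right side is increasing in $C$. So by \eqref{eq:contract} each further cluster, with its connecting edge, contributes a factor at most $0.98$. The total is at most $nD_k(t)\sum_j(j+1)^{k+1}0.98^j$. Now use Lemma~\ref{lem:dist}.
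\end{proof}

\begin{lem}\label{lem:chain}
We have $\max\{\dist_H(x,y):x\lr y\text{ in }H_T\}=O_P(\ell_TN^{1/8})$.
\end{lem}

\begin{proof}
Choose $t_0<\dots<t_k=T$ with $\rho_{t_j}=64^{k-j}\eps$ and $u/64<\rho_{t_0}\le u$. Let $X_j$ be the maximum of $\dist_H(x,y)$ over pairs connected in $H_{t_j}$. Let $Z_j^8$ be the sum of $\dist_H(x,y)^8$ over these pairs. We claim that
\begin{equation}\label{eq:rec}
X_j\le4X_{j-1}+2+(\zeta_{t_{j-1}}/4)^{-1/4}Z_j .
\end{equation}

Take a path from $x$ to $y$ in $H_{t_j}$. If it meets no $t_{j-1}$-heavy cluster, it lies in $H_{t_{j-1}}$, and $\dist_H(x,y)\le X_{j-1}$. Otherwise let $C$ and $C'$ be the first and last such clusters that it meets. The parts of the path before $C$ and after $C'$ lie in $H_{t_{j-1}}$. Thus $x$ is within distance $X_{j-1}+1$ of $C$, and $y$ is within the same distance of $C'$. Both clusters have $\dist_H$-diameter at most $X_{j-1}$. All pairs in $C\times C'$ are connected in $H_{t_j}$, so one of them has $\dist_H^8\le Z_j^8/(|C||C'|)$. This proves \eqref{eq:rec}.

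Put $w_t=\ell_t(n\chi_t/\zeta_t^2)^{1/8}$. By \eqref{eq:rates} and Lemma~\ref{lem:dist}, $(\log w)'=(5/8+o(1))/\rho\ge1/(2\rho)$. Hence $w_{t_j}\ge8w_{t_{j-1}}$. Also $\zeta_{t_j}\asymp\zeta_{t_{j-1}}$. Taking $L^8$ norms in \eqref{eq:rec} and using Lemma~\ref{lem:light},
\[
\|X_j\|_8\le4\|X_{j-1}\|_8+2+Cw_{t_j}.
\]
Since $\zeta_{t_0}$ is bounded, $w_{t_0}\gtrsim1$ and $\|X_0\|_8\le\|Z_0\|_8\lesssim w_{t_0}$. Induction gives $\|X_k\|_8\lesssim w_T$.
\end{proof}

\subsection{Asymptotics for the blobs}
For the rest of Section~\ref{sec:pf1}, $\chi,\zeta,\ell,m_k$ and $h$ refer to time $T$. Note that $n\chi=N\zeta^2$. The \emph{blobs} are the clusters of $G_T$. A blob is \emph{tiny} if its size is less than $\zeta N^{-7}$. As in \cite{BBN}, we first set the tiny blobs aside. We write $\sum'$ for a sum over the other blobs.

\begin{lem}\label{lem:blobs}
We have $\E\sum_{B\text{ tiny}}|B|^2\lesssim n\chi N^{-2}$, and
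\begin{gather*}
\sum\nolimits'|B|^2=n\chi(1+O_P(N^{-1/2})),\qquad
\sum\nolimits'|B|^3\sim n\chi\zeta,\qquad
\sum\nolimits'\sum_{x,y\in B}h(x,y)\sim n\chi\ell,\\
\max_B|B|=O_P(\zeta N^{1/8}),\qquad\max_B\operatorname{diam}(B)=O_P(\ell N^{1/8}).
\end{gather*}
\end{lem}

\begin{proof}
If $\eps N^2>u$, then $\zeta\le\chi^2\lesssim N^4$, and there are no tiny blobs. Otherwise take $t$ with $\rho_t=\eps N^2$. By \eqref{eq:rates}, $\zeta_t\ge\zeta N^{-6}$, so a tiny blob consists of $t$-light clusters. It is therefore connected in $H_t$, for $H=G_T$. Since $\chi_t\lesssim\chi N^{-2}$, Lemma~\ref{lem:light} gives the first claim.

It follows that tiny blobs contribute negligibly to the three sums; for the third, use H\"older's inequality and $D_8\lesssim\chi\ell^8$. So we may sum over all blobs. The means are then $n\chi$, $n\chi\zeta$ and $n\chi\ell$.

Connections in distinct clusters occur disjointly. The BK inequality therefore gives
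\[
\operatorname{Var}\sum_B|B|^k\le\E\sum_B|B|^{2k}=nm_{2k-1}.
\]
For $k=2,3$, Lemma~\ref{lem:size} shows that this is $O(1/N)$ times the squared mean.

In the same way, the number of pairs with $1\le h(x,y)\le j$ has variance at most $nm_3\lesssim(n\chi)^2/N$, for every $j\le\infty$. Now
\[
h\wedge k=\sum_{j=0}^{k-1}\big(\ind\{h\ge1\}-\ind\{1\le h\le j\}\big).
\]
With $k=\lceil K\ell\rceil$ and $K\ge1$, the sum $\sum_{x,y}(h\wedge k)$ thus has standard deviation $O(Kn\chi\ell N^{-1/2})$. The remainder $\sum_{x,y}(h-k)^+$ has mean at most $nD_8/k^7\lesssim n\chi\ell K^{-7}$. Let $n\to\infty$ and then $K\to\infty$.

Finally, $\E\sum_B|B|^8=nm_7\lesssim N\zeta^8$. The diameter bound is Lemma~\ref{lem:chain} with $H=G_T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}
The graph $G$ is obtained from $G_T$ by adding edges at the constant rate $p=\eps/n$. Call these edges \emph{new}. Let $G'$ consist of the non-tiny blobs together with, for each pair of them joined by a new edge, one such edge chosen uniformly. Given $G_T$, the graph $G'$ is the graph of Theorem~\ref{thm:blob}, with
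\[
x_B=|B|/M,\qquad q=pM^2=\eps\chi N^{1/3}.
\]
Lemma~\ref{lem:dist} implies $\ell\to\infty$. So Lemma~\ref{lem:blobs} gives
\begin{gather*}
\sigma_2=N^{-1/3}(1+O_P(N^{-1/2})),\qquad\sigma_3\sim N^{-1},\qquad\tau\sim\tau+\sigma_2\sim\ell N^{-1/3},\\
x_{\max}=O_P(N^{-13/24}),\qquad x_{\min}\ge N^{-23/3},\qquad\Delta=O_P(\ell N^{1/8}).
\end{gather*}
In particular $q-1/\sigma_2=N^{1/3}(\eps\chi-1)+O_P(N^{-1/6})$. All hypotheses of Theorem~\ref{thm:blob} hold in probability, with $\eta_0=1/10$ and $r_0=24$, and $\sigma_2^2/(\sigma_2+\tau)\sim1/A$. Applying the theorem conditionally along almost surely convergent subsequences, we find that $G'$ converges to $\Crit(\lambda)$ with scales $(A,M)$.

Fix $i$ and write $C'=\cC_i(G')$. We compare $C'$ with $\cC_i(G)$ in three steps. All expectations below are conditional on $G_T$ and $G'$.

\emph{Step 1: whp no discarded edge has both ends in $C'$.}
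A Poisson$(\mu)$ variable conditioned to be positive has mean at most $1+\mu$. So the expected number of such edges is at most $p\sum|B|^2+p\sum|B||\tilde B|$. The sums run over the blobs of $C'$ and over its adjacent pairs of blobs. Let $\mathfrak s$ be the surplus of $C'$ with blobs contracted. Using a spanning tree of the contracted graph, we bound the expectation by
\[
qx_{\max}\big(2|C'|/M+\mathfrak s\,x_{\max}\big)=O_P(N^{1/3-13/24})=o_P(1).
\]

\emph{Step 2: connections through tiny blobs.}
Regard the components of $G'$ and the tiny blobs as nodes. No new edge joins two components of $G'$, and the new edges touching tiny blobs are independent of $G'$. Put
\[
a=p\sum_{B\text{ tiny}}|B|^2=O_P(N^{-2}),\qquad a'=p\sum_j|\cC_j(G')|^2=O_P(N^{1/3}).
\]
The second bound uses the $\ell^2$ convergence in Theorem~\ref{thm:blob}.

Consider node sequences that contain a tiny blob and have no two consecutive components of $G'$. Weight such a sequence by the product of $p|U|^2$ over its nodes $U$. The total weight is at most
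\[
\Theta=(1+a')\sum_{k\ge1}\big(a(1+a')\big)^k=O_P(N^{-4/3}).
\]
The expected number of node cycles through $C'$, including double edges, is at most $p|C'|^2\Theta=O_P(N^{-1})$. Together with Step 1, this shows that whp $C'$ is isometrically embedded in $G$.

Let $\Xi$ count the ordered pairs that are connected in $G$ but do not lie in a common component of $G'$. Summing over self-avoiding node paths, its expectation is at most $\Theta/p=O_P(\zeta^2N^{-1/3})$. If $C$ is a component of $G$ and $C^*$ is the largest component of $G'$ inside it (empty if there is none), then $|C|(|C|-|C^*|)\le\Xi$. For fixed $\delta>0$, therefore, all $C$ with $|C|\ge\delta M$ satisfy $|C|-|C^*|=O_P(\zeta/N)$, uniformly in $C$. The limit masses are positive and distinct. It follows that whp
\[
C'\subseteq\cC_i(G)\qquad\text{and}\qquad|\cC_i(G)\setminus C'|<\zeta/4 .
\]

\emph{Step 3: the Hausdorff distance.}
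On the last event, every blob in $\cC_i(G)\setminus C'$ is $T$-light. Each of its vertices is therefore joined in $H_T$, for $H=G$, to a neighbor of $C'$. By Lemma~\ref{lem:chain}, all these vertices are within distance $O_P(\ell N^{1/8})=o_P(A)$ of $C'$. Their number is $o(M)$. Hence the rescaled GHP distance between $C'$ and $\cC_i(G)$ tends to zero in probability. \qed

\section{Proofs: Associated random graph models}\label{sec:pf2}

\subsection{Proofs of Theorem~\ref{thm:trans} and Corollary~\ref{cor:power}}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Redefine $W(x,x)=W_{\min}$. This does not change the graph, and it only increases $\Phi$. Let $z_0=W_{\min}\wedge n^{-7/6}$. On $[z_0,W_{\min}]$ we have $\Phi(z)=nz$. So Condition~\ref{cond:spread} extends to all sequences $z\ge z_0$, and in particular $nz_0^{3/4}\to\infty$.

\emph{The flow.} Let $k$ be the largest integer with $2^k\Phi(z_0)\le1$. For $j\le k$ define $z_j$ by $\Phi(z_j)=2^j\Phi(z_0)$, and put $F_j=(W\wedge z_j)/2$. For $\beta\ge1/2$, start from $\kappa_0=\beta W-F_k$. Add the kernels $F_j-F_{j-1}$, for $j=k,k-1,\dots,1$, each at unit speed. What remains is the constant $F_0=\eps/n$, where $\eps=nz_0/2$. Thus $\rho_0\ge1/4$, $\eps\to0$ and $n\eps^3\to\infty$.

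While $F_j-F_{j-1}$ is being added, $\Phi(z_j)/4\le\rho_t\le\Phi(z_j)/2$, and we may take $1/v_t=2z_j/\Phi(z_j)$. So
\begin{equation}\label{eq:rv}
\frac1{\rho_t^3v_t}\le\frac{128z_j}{\Phi(z_j)^4}.
\end{equation}
Since $\Phi(z)\ge z\wedge1$, $\rho_t\to0$ forces $z_j\to0$. The right side of \eqref{eq:rv} then tends to zero.

\emph{The choice of $\beta$.} The moments at time $T$ are continuous in $\beta$. At $\beta=1/2$ we have $\chi_T\le2$, and $\chi_T\to n$ as $\beta\to\infty$. Let $\beta'$ be the first value with $\eps\chi_T=2$. On $[1/2,\beta']$ we have $N\ge n/\chi_T^3\ge n\eps^3/8\to\infty$. For large $n$ we can therefore choose $\beta_n$ in this interval with $N^{1/3}(\eps\chi_T-1)=\lambda$. Parts (a) and (c) of Condition~\ref{cond:flow} now hold.

\emph{A backward bootstrap.} By \eqref{eq:m12} and $m_3\le3\chi^5$,
\[
-1\le(1/\chi)'\le-1+3\chi^3/v .
\]
Fix $\delta\in(0,1/4)$. Choose $u$ so that $\rho_t^3v_t\ge24/\delta$ whenever $\rho_t\le u$ and $n$ is large. For large $n$ we also have $|1/\chi_T-\eps|\le\delta\eps$. Suppose $\rho_t\le u$ and $\chi_s\le2/\rho_s$ for all $s\in[t,T]$. Integration then gives $|1/\chi_t-\rho_t|\le\delta\rho_t$, and in particular $\chi_t\le4/(3\rho_t)$. By continuity these bounds hold whenever $\rho_t\le u$. With \eqref{eq:crude} and \eqref{eq:rv}, this proves Condition~\ref{cond:flow}(b). So Theorem~\ref{thm:univ} applies.

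\emph{The scales.} Suppose $\Phi(z)\gtrsim z^\theta$. We may assume $\theta\ge1/7$, so that this bound holds down to $z_0$. Then $e_t\lesssim\rho_t^{1/\theta-4}$, and the right side of \eqref{eq:slow} has bounded integral. Both $\phi$ and $\ell/\chi$ are of order one when $\rho=u$, and hence also at time $T$. Now use \eqref{eq:scales}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
Put $a=s/d$. The $k$-th largest weight at a vertex is comparable to $k^{-a}/\sum_{j\le n}j^{-a}$. Let $W_{\min}\le z\le1$. If $a<1$, then $\Phi(z)\gtrsim nW_{\min}\gtrsim1$. If $a=1$, then $\Phi(z)\gtrsim1$ for $z\ge n^{-1/2}$, and $\Phi(z)\gtrsim1/\log n\gtrsim z^{1/5}$ otherwise. If $1<a<4/3$, then $\Phi(z)\gtrsim z^{1-1/a}$, and $1-1/a<1/4$.
\end{proof}

\subsection{Comparison with the infinite lattice}
In this subsection and the next, $\alpha$ is as in Theorem~\ref{thm:lr}. Let $J_r(x)=(J(x)-r^{-d-\alpha})^+$ be the cut-off kernel of \cite{H1}. On $\HH$, the values $r=b^k$ give the truncated models of \cite{Hier}. On $\Z^d$ we set $b=2$.

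Barred quantities such as $\bar m_k(r)$ refer to the kernel $\beta_cJ_r$ on $\LL$. Unbarred quantities with argument $r$ refer to $G(\beta_cJ_r^L)$. Throughout, $r\ge r_*$ for a large constant $r_*$. Put
\[
g(r)=\begin{cases}1,&\alpha<d/3,\\(\log r)^{-1/2},&\alpha=d/3,\end{cases}\qquad
\eta(r)=r^{3\alpha-d}g(r)^2,\qquad
\bar\rho(r)=\beta_c\sum_x(J-J_r)(x).
\]
Then $\eta$ decreases to zero, $\bar\rho(r)\asymp r^{-\alpha}$, and $|d\bar\rho/dr|\asymp r^{-\alpha-1}$.

\begin{thm}[Hutchcroft]\label{thm:H}
For each $k\ge1$ there is $c_k>0$ such that
\[
\bar m_k(r)\sim c_k\,r^{(2k-1)\alpha}g(r)^{k-1}
\]
as $r\to\infty$ through powers of $b$. On $\Z^d$, moreover, $\sum_x\|x\|^p\,\bar\pr_r(0\lr x)\le C_pr^{p+\alpha}$ for all $p>0$.
\end{thm}

For $\HH$ this is in \cite{Hier}. For $\Z^d$ it is in \cite{H1} when $\alpha<d/3$, and in \cite{H1,H3} when $\alpha=d/3$; the last bound is the condition (CL) of \cite{H2}. By monotonicity, the moment estimates hold up to constants for all $r$.

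\begin{lem}\label{lem:compare}
\begin{enumerate}
\item[(a)] $m_k(r)\le\bar m_k(r)$ for all $k$, $r$ and $L$.
\item[(b)] $\chi(r)\ge\bar\chi(r)(1-C_p(r/L)^p)$ for $r\le L$ and every $p>0$.
\item[(c)] For fixed $\delta>0$, $m_2(r)\sim\bar m_2(r)$ uniformly in $r\le L^{1-\delta}$.
\item[(d)] For fixed $r$, $m_k(r)\to\bar m_k(r)$ and $D_1(r)\to\bar D_1(r)$ as $L\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We use the lifting argument of \cite{BS,HH}. Explore the cluster in $V_L$, assigning a lift to each vertex when it is found. To test for edges from $x$ to an unfound vertex $y$, examine the edges in $\LL$ from the lift of $x$ to all lifts of $y$. These have not been examined before, and they have the correct total rate. The lifts obtained are distinct vertices of one cluster of $\LL$. So the cluster size in $V_L$ is stochastically at most that in $\LL$. This argument applies to any kernel.

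(b), (c) For small $c>0$, the ball $U$ of radius $cL$ maps injectively into $V_L$. The model restricted to $U$ can thus be coupled as a subgraph of $G(\beta_cJ_r^L)$. On $\HH$, the cluster of $0$ lies in the ball of radius $r$, and both claims follow.

On $\Z^d$, let $R(\gamma)$ be the greatest distance in norm that a path $\gamma$ reaches from its starting point. Put
\[
Y(r)=\sum_z\bar\E_r\max\{R(\gamma)^p:\gamma\text{ an open self-avoiding path from }0\text{ to }z\},
\]
with $\max\emptyset=0$. The cut-off model is subcritical and has finite range, so Russo's formula applies. A path using a new edge $xy$ splits into disjoint paths $\gamma_1$ from $0$ to $x$ and $\gamma_2$ from $y$ to $z$. It satisfies
\[
R(\gamma)^p\le R(\gamma_1)^p+2R(\gamma_2)^p+C_p(\|x\|+r)^p .
\]
Apply the BK inequality to the increasing events that a path with $R^p>w$ exists, and integrate over $w$. With Theorem~\ref{thm:H}, this gives
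\[
\frac{dY}{dr}\le\Big|\frac{d\bar\rho}{dr}\Big|\,\bar\chi\,\big(3Y+C_pr^{p+\alpha}\big)\le\frac{C_0Y+C_p'r^{p+\alpha}}{r},
\]
where $C_0$ does not depend on $p$. For $p>C_0$ we get $Y(r)\lesssim r^{p+\alpha}$.

Now $\bar\chi(r)-\chi(r)\le Y(r)/(cL)^p$, which proves (b). The probability $\pi$ that the cluster of $0$ leaves $U$ obeys the same bound. Since $\bar m_2-m_2\le(\bar m_4\pi)^{1/2}$ and $p$ can be arbitrarily large, (c) follows.

(d) The finite-range models converge locally, and (a) gives uniform integrability.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lr}}

\emph{Step 1: the flow.}
Let $I_r$ be the indicator of $\{0<\|x\|\le r\}$. Then $\partial_rJ_r=(d+\alpha)r^{-d-\alpha-1}I_r$. For $r\ge L$, each entry of $I_r^L$ is $1+O(L/r)$ times the average entry. Fix $K$ large and put $R=KL$. Then all entries of $\beta_c(J-J_R)^L$ lie between $\frac78\bar\rho(R)/n$ and $\frac98\bar\rho(R)/n$. Put $\eps_0=\frac34\bar\rho(R)$.

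The flow first follows $\beta_cJ_r^L$ from $r=r_*$ to $r=R$, parametrized by added mass. In a last stage it adds the kernel $\beta_c(J-J_R)^L-\eps_0/n$, which has mass $\bar\rho(R)/4$. Write $r=r(t)$ for the cut-off at time $t$, with $r=R$ in the last stage. We may take $v_t\asymp r^d$ throughout. Put $\rho_t^0=\eps_0+T-t$. Before the last stage, $\rho^0_t=\bar\rho(r)$.

\emph{Step 2: a priori bounds.} We claim that, along the whole flow,
\begin{equation}\label{eq:apriori}
\chi_t\asymp r^\alpha,\qquad m_k(t)\lesssim r^{(2k-1)\alpha}g(r)^{k-1}\quad(k\le4).
\end{equation}
Before the last stage this follows from Theorem~\ref{thm:H}, Lemma~\ref{lem:compare}(a),(b) and monotonicity. Wherever \eqref{eq:apriori} holds, \eqref{eq:m12} gives
\begin{equation}\label{eq:drift}
\big|(1/\chi_t-\rho_t^0)'\big|\lesssim\eta(r),\qquad|\phi_t'|\lesssim r^\alpha\eta(r)g(r).
\end{equation}
Integrate the first bound between fixed cut-offs $r<r'$. Let $L\to\infty$, and then $r'\to\infty$. This yields
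\begin{equation}\label{eq:inf}
|1/\bar\chi(r)-\bar\rho(r)|\lesssim\eta(r)\bar\rho(r).
\end{equation}
In the last stage, therefore, $1/\chi_t\ge1/\bar\chi(R)-\bar\rho(R)/4\ge\bar\rho(R)/2$. By \eqref{eq:mk} and log-convexity, $m_k'\le C_k\chi m_k$. So the moments change by bounded factors in that stage. This proves \eqref{eq:apriori} and \eqref{eq:drift} on all of $[0,T]$.

\emph{Step 3: the second moment.}
Fix $\delta\in(0,1/2)$, and let $r_2$ be the largest power of $b$ not exceeding $L^{1-\delta}$. By Lemma~\ref{lem:compare}, $\phi(r)\asymp g(r)$ for $r\le r_2$, and $\phi(r_2)\sim c_2c_1^{-3}g(r_2)$. At all later times, \eqref{eq:drift} gives
\[
|\phi_t-\phi(r_2)|\lesssim\int_{r_2}^{2R}\eta(r)g(r)\,\frac{dr}r\lesssim(\delta+o(1))\,g(L),
\]
with constants independent of $\delta$. Taking $\delta$ small, and then letting $\delta\to0$, we obtain
\begin{equation}\label{eq:phi}
\phi_t\asymp g(r)\ \text{ on }[0,T],\qquad\phi_T\sim c_2c_1^{-3}g(L).
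\end{equation}
Consequently $N\asymp1/\eta(L)\to\infty$, $\chi_t^3/v_t\lesssim1$ and $e_t\lesssim r^{3\alpha-d}g(r)$. The last bound tends to zero as $r\to\infty$. By \eqref{eq:scales} and \eqref{eq:phi}, $M\sim M_n$ for a suitable constant $c$.

\emph{Step 4: the position in the window.}
Put $\omega=\eta(L)^{-1/(2d)}\to\infty$ and $r_1=L/\omega$. Then $\eta(r_1)\lesssim\omega^{d-3\alpha}\eta(L)$. For $r\le r_1$, Lemma~\ref{lem:compare}(a),(b) and \eqref{eq:inf} give
\[
|1/\chi_t-\rho_t^0|\lesssim\bar\rho(r)\big(\eta(r)+\omega^{-d-\alpha}\big).
\]
At all later times, integrating \eqref{eq:drift} from $r_1$ gives
\[
|1/\chi_t-\rho_t^0|\lesssim L^{-\alpha}\omega^\alpha\big(\eta(r_1)+\omega^{-d-\alpha}\big)\lesssim L^{-\alpha}\eta(L)^{1/2}\asymp\eps_0N^{-1/2}.
\]
Hence $\rho_t^0\chi_t\to1$ whenever $r\to\infty$, and $N^{1/3}(\eps_0\chi_T-1)=O(N^{-1/6})$.

The kernel in the theorem is $\kappa_T+\eps/n$, with $\eps=\eps_0+\lambda n/M_n^2$. Since $n/M^2=N^{-1/3}/\chi_T$, we have $\rho_t\sim\rho_t^0$ and $N^{1/3}(\eps\chi_T-1)\to\lambda$. So Condition~\ref{cond:flow} holds. Theorem~\ref{thm:univ} gives the convergence, with $A_n=A$, which does not depend on $\lambda$.

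\emph{Step 5: the distance scale.}
Lemma~\ref{lem:basic}(b) says that $\phi\le\ell/\chi\le1$. With \eqref{eq:scales} and \eqref{eq:phi}, this gives the bounds on $A_n$ when $\alpha=d/3$. If $\alpha<d/3$, then by \eqref{eq:slow} the quantity $\log(\ell/\chi)$ changes by $O(r^{3\alpha-d})$ between cut-off $r$ and time $T$, uniformly in large $L$. At each fixed $r$ it converges as $L\to\infty$, by Lemma~\ref{lem:compare}(d). Hence $\ell_T/\chi_T$ has a positive limit, and $A_n\sim c'n^{1/3}$. \qed

\subsection{Proof of Theorem~\ref{thm:converse}}
Put $\theta=(d-\alpha)/(d+\alpha)<1/2$. In the stated range, the critical cluster on $\LL$ has at least $k$ vertices with probability of order $k^{-\theta}$ \cite{Hier,H2}. By the lifting argument of Lemma~\ref{lem:compare}(a),
\begin{equation}\label{eq:tail}
\pr(|\cC(o)|\ge k)\lesssim k^{-\theta}\qquad\text{in }G(\beta_cJ^L).
\end{equation}

Next we show $\chi\gtrsim L^\alpha$, following \cite{BB}. By \cite{DT}, every finite $S\subseteq\LL$ containing $0$ satisfies
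\[
\beta_c\sum_{x\in S}\pr_{\beta_c}(0\lr x\text{ in }S)\sum_{y\notin S}J(x-y)\ge1 .
\]
On $\HH$, take $S$ to be the ball of radius $L$; the inner sum is $O(L^{-\alpha})$. On $\Z^d$, take $S=[-k,k]^d$ and average over $L/8\le k\le L/4$. The inner sum is $O((k+1-\|x\|_\infty)^{-\alpha})$, whose average is $O(L^{-\alpha})$ because $\alpha<1$. All these sets embed in $V_L$, so $\chi\gtrsim L^\alpha$.

Let $Q=\min\{k:\pr(|\cC_1|\ge k)\le1/e\}$. The universal tightness theorem \cite[Theorem 2.2]{Hpow} gives absolute constants $C,c>0$ such that
\[
\pr(|\cC(o)|\ge wQ)\le Ce^{-cw}\,\pr(|\cC(o)|\ge Q)\qquad(w\ge1).
\]
With \eqref{eq:tail}, this yields $\chi\lesssim Q^{1-\theta}$. Hence $Q\gtrsim L^{(d+\alpha)/2}$, that is, $Q^{1+\theta}\gtrsim n$.

Suppose the convergence held along a subsequence. Then $Q\lesssim M_n$. For each $\delta>0$,
\[
\E\sum_i\frac{|\cC_i|}{M_n}\ind\{|\cC_i|>\delta M_n\}=\frac n{M_n}\pr(|\cC(o)|>\delta M_n)\lesssim\frac{n\delta^{-\theta}}{M_n^{1+\theta}}\lesssim\delta^{-\theta}.
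\]
By Fatou's lemma, $\E\sum_i\gamma_i(\lambda)\ind\{\gamma_i(\lambda)>\delta\}\lesssim\delta^{-\theta}$. But this expectation is asymptotic to $(2/\pi)^{1/2}\delta^{-1/2}$ as $\delta\to0$ \cite{JS}. Since $\theta<1/2$, this is a contradiction. \qed

\section{Discussion}\label{sec:disc}

At $\alpha=d/3$, the distance scale is given by \eqref{eq:scales} in terms of a mean distance, but we locate it only between two powers of $\log n$. Finding the exponent would require the second-order term in Lemma~\ref{lem:dist}. At that endpoint we also cross the window by adding a constant to the kernel; we have not determined the width of the window in $\beta$.

On $\Z^d$, the case $\alpha=d/3\ge2$ is not covered. Theorem~\ref{thm:converse} has content on $\Z^d$ only for $d\le2$. For $d>6$, the \ER{} class should extend to every $\alpha$, because the short edges alone then produce mean-field behavior. Our method does not detect this.

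Transitivity reduces the flow to scalar differential inequalities. Our results therefore do not contain the graphon theorem of \cite{BBBSW}. A version of Theorem~\ref{thm:univ} that tracks the leading eigenvector of the two-point function might unify the two.

\end{document}
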